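\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\bA}{\mathbf A}
\newcommand{\1}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[The $A_2$ theorem for matrix and operator weights]{The $A_2$ theorem for matrix and operator weights: a linear bound in the determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The linear bound of the $A_2$ theorem is false for matrix weights, and for operator weights the $\bA_2$ condition does not even imply boundedness. We show that both failures disappear when the norm in the $\bA_2$ characteristic is replaced by the determinant. Every Calder\'on--Zygmund operator has norm at most $C\sup_I\det\av W_I\det\av{W^{-1}}_I$ on $L^2(W)$, with $C$ independent of the dimension. No weaker bound on the eigenvalues gives boundedness in all dimensions.
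\end{abstract}
\maketitle

\section*{Notation}
\begin{itemize}
\item[] $\av f_I$ is the average of $f$ over the set $I$, and $|I|$ is the measure of $I$.
\item[] $|e|$ is the Euclidean norm of a vector, and $\|A\|$ is the operator norm of a matrix.
\item[] $q=p/(p-1)$ is the exponent dual to $p$.
\item[] $\ch I$ is the set of maximal cubes of a given family $\cS$ strictly inside $I$, and $\ch^kI$ is the $k$th generation of $\cS$ below $I$.
\item[] $E_I$ is the part of $I$ not covered by $\ch I$.
\item[] $a\preceq b$ means $a\le D^Cb$. Here $D\ge2$ is the parameter in \eqref{R1} and \eqref{R2}, and $C$ depends only on $p$ and $n$.
\end{itemize}

\section{Definitions and main results}

A matrix weight is a function $W$ on $\R^n$ whose values are positive definite $d\times d$ matrices. The norm in $L^p(W)$ is $\|W^{1/p}f\|_{L^p}$, and we assume that $W$ and $W^{-q/p}$ are locally integrable. Throughout, $T$ is a Calder\'on--Zygmund operator: it is bounded on $L^2(\R^n)$ and has a scalar kernel satisfying the standard size and H\"older estimates. It acts on vector functions coordinatewise. The Hilbert transform is denoted by $\cH$.

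Let $p=2$. For a cube $I$ let $\lambda_1(I)\ge\dots\ge\lambda_d(I)$ be the eigenvalues of
\[
\av W_I^{1/2}\av{W^{-1}}_I\av W_I^{1/2}.
\]
They are all at least $1$, and we put $\lambda_k(I)=1$ for $k>d$. The usual characteristic is $[W]_{\bA_2}=\sup_I\lambda_1(I)$. We define
\[
[W]_{\det}:=\sup_I\prod_k\lambda_k(I)=\sup_I\,\det\av W_I\,\det\av{W^{-1}}_I .
\]
For a scalar weight both are the classical $A_2$ characteristic. In general $[W]_{\bA_2}\le[W]_{\det}\le[W]_{\bA_2}^d$, so in each finite dimension they define the same class.

\begin{thm}\label{t:det}
There is a constant $C_T$, independent of $d$ and $W$, such that
\[
\|T\|_{L^2(W)\to L^2(W)}\le C_T\,[W]_{\det}.
\]
The same bound holds for operator weights on a separable Hilbert space.
\end{thm}

Operator weights are defined in Section \ref{s:op}. The power $1$ is optimal, as it already is for $d=1$. The next theorem shows that the hypothesis is optimal too.

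\begin{thm}\label{t:iff}
Let $Q_1\ge Q_2\ge\dots\ge1$. Consider the matrix weights on $\R$, of all sizes, such that $\lambda_k(I)\le Q_k$ for all $k$ and $I$. The norms $\|\cH\|_{L^2(W)\to L^2(W)}$ are uniformly bounded over this class if and only if $\prod_kQ_k<\infty$.
\end{thm}

For example, the condition $\lambda_k(I)\le1+\varepsilon/k$ is insufficient for every $\varepsilon>0$.

The proof also shows where the exponent $3/2$ of the matrix theory comes from. Define the \emph{effective rank} of a cube by
\[
r(I):=1+\sum_k\bigl(1-\lambda_k(I)^{-1}\bigr)\le d+1 .
\]

\begin{thm}\label{t:two}
Let $Q_k=\sup_I\lambda_k(I)$ and $r=\sup_Ir(I)$. Then, with $C=C(n)$,
\[
\|T\|_{L^2(W)\to L^2(W)}\le C_T\,(2r)^{C}\,Q_1Q_2^{1/2}.
\]
\end{thm}

So in fixed dimension the linear bound in $[W]_{\bA_2}$ is true whenever the second eigenvalue is bounded, and the growth $[W]_{\bA_2}^{3/2}$ requires $Q_2\asymp Q_1$.

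No smaller monomial works. Suppose that $CQ_1^aQ_2^b$, with $a,b\ge0$, bounds $\cH$ for all $2\times2$ weights. The weights $\diag(w,1)$ give $a\ge1$, and the example of \cite{DPTV} gives $a+b\ge3/2$. Hence $Q_1^aQ_2^b\ge Q_1Q_2^{1/2}$. We do not claim that the bound is attained when $1\ll Q_2\ll Q_1$.

For general $p$, choose positive matrices $X_I,Y_I$, called reducing matrices (see \cite{Go}), such that for all $e\in\C^d$
\begin{equation}\label{red}
1\le\frac{|X_Ie|}{\av{|W^{-1/p}e|^q}_I^{1/q}}\le\sqrt d,\qquad
1\le\frac{|Y_Ie|}{\av{|W^{1/p}e|^p}_I^{1/p}}\le\sqrt d .
\end{equation}
Put $[W]_{p,\det}=\sup_I(\det X_I\det Y_I)^p$. Another choice of $X_I,Y_I$ changes this by a factor depending only on $d$ and $p$. For $d=1$ it equals $[w]_{A_p}$.

\begin{thm}\label{t:p}
For $1<p<\infty$,
\[
\|T\|_{L^p(W)\to L^p(W)}\le C_{T,p,d}\,[W]_{p,\det}^{\max\{1,\,1/(p-1)\}}.
\]
\end{thm}

This is the sharp scalar exponent. For $p\ne2$ we do not obtain constants independent of $d$.

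\section{Introduction}

\subsection{Motivation}
If $W$ is the spectral density of a stationary vector process, the norm of $\cH$ on $L^2(W)$ measures how close the past of the process comes to its future. The same norm controls the inverse of a block Toeplitz operator in terms of the factors of its symbol. In both problems one would like a quantity, computed from the averages of $W$ and $W^{-1}$, that controls the norm as efficiently as in the scalar case and does not deteriorate as components are added. The characteristic $[W]_{\bA_2}$ has neither property. Theorem \ref{t:det} says that $[W]_{\det}$ has both.

\subsection{The scalar case}
Hunt, Muckenhoupt and Wheeden \cite{HMW} described the weights for which $\cH$ is bounded. The linear bound in $[w]_{A_2}$ is due to Petermichl \cite{Pe} for $\cH$ and to Hyt\"onen \cite{Hy} in general. Power weights show that it cannot be improved \cite{Bu}. Hyt\"onen and P\'erez \cite{HP} refined it to a bound in which the $A_\infty$ characteristics of $w$ and $w^{-1}$ are added.

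\subsection{Matrices and operators}
Treil and Volberg \cite{TV1} proved that the matrix $\bA_2$ condition characterizes the boundedness of $\cH$. Determinants of averages are a tool in that proof, and they appear in the description of completely regular processes in \cite{TV2}.

Nazarov, Petermichl, Treil and Volberg \cite{NPTV} obtained the bound $C_d[W]_{\bA_2}^{3/2}$, in which the two $A_\infty$ characteristics are multiplied. In terms of the determinant this gives $C_d[W]_{\det}^{3/2}$. Domelevo, Petermichl, Treil and Volberg \cite{DPTV} then disproved the matrix $\bA_2$ conjecture by showing that $3/2$ is attained. The same holds for the Poisson characteristic \cite{DKPTV}, and Jiao, Quan, Wu and Xie \cite{JQWX} found the sharp exponent in $L^p$. In the dyadic example of \cite{DPTV}, both eigenvalues equal the characteristic on every stopping interval. This feature is the starting point of the present paper.

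Gillespie, Pott, Treil and Volberg \cite{GPTV} showed that no bound in terms of $[W]_{\bA_2}$ can be independent of $d$; see \cite{HLYY} for Banach spaces and other exponents. Sufficient conditions for operator weights were given by Katz and Pereyra \cite{KP} and by Pott \cite{Po}. Pott's condition, a reverse H\"older inequality for operator norms, is the closest in spirit to Lemma \ref{l:rank} below. To our knowledge, neither a linear bound nor the exact threshold in terms of the eigenvalues was known.

\subsection{The idea of the proof}
We use Lerner's sparse domination \cite{Le} with a Hilbert norm that changes from cube to cube. Unlike convex body domination, it costs nothing in the dimension.

Each sparse cube $I$ carries two measures: $\mu_I$, built from $W^{-1}$, and $\nu_I$, built from $W$. Each of them can survive for about $Q_1$ generations, and using only this gives the exponent $3/2$. The main point is that they can survive \emph{together} for only about $Q_2$ generations. A measure that survives longer must be aligned with the top eigenvector, and two aligned measures separate in a single step. A colouring of the cubes converts this separation into the estimate.

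The example for Theorem \ref{t:iff} uses triangular weights and commutators, as in \cite{GPTV}, and the link with triangular truncation found in \cite{NPiTV}. The new ingredient is a Volterra matrix discretized with unequal steps, which are prescribed by the sequence $Q_k$.

\section{Preliminaries}

In Sections 3--5 we assume $p\ge2$, so $q\le p$. We write $X=W^{-1/p}$ and $Y=W^{1/p}$.

\subsection{Reducing matrices and the effective rank}
For $p=2$ we take $X_I=\av{W^{-1}}_I^{1/2}$ and $Y_I=\av W_I^{1/2}$. For $p>2$ we use \eqref{red}. Let
\[
M_I:=Y_IX_I,
\]
and let $s_1(I)\ge s_2(I)\ge\dots$ be its singular values, with $s_2=1$ if $d=1$. H\"older's inequality gives $|(e,e')|\le|X_Ie|\,|Y_Ie'|$, so they are all at least $1$. For $p=2$ we have $s_k^2=\lambda_k$.

The dimension will enter only through a constant $D\ge2$ for which
\begin{gather}
|X_Ie|^q\le D\av{|Xe|^q}_I,\qquad |Y_Ie|^p\le D\av{|Ye|^p}_I\qquad(e\in\C^d),\label{R1}\\
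\av{\|XX_I^{-1}\|^q}_I\le D,\qquad \av{\|YY_I^{-1}\|^p}_I\le D.\label{R2}
\end{gather}
Testing \eqref{red} on an orthonormal basis shows that $D=2d^p$ always works. For $p=2$ there is a better choice.

\begin{lm}\label{l:rank}
For $p=2$, conditions \eqref{R1} and \eqref{R2} hold with $D=2r(I)$.
\end{lm}

\begin{proof}
Condition \eqref{R1} holds with constant $1$. Put $F=X_I^{-1}W^{-1}X_I^{-1}$. Then $\|XX_I^{-1}\|^2=\|F\|$, $\av F_I=\mathbf I$, and $\av{F^{-1}}_I=M_I^*M_I$ has the eigenvalues $\lambda_k$. Let $P$ be the spectral projection of $M_I^*M_I$ for the eigenvalues greater than $2$, and let $P'=\mathbf I-P$. Since $F\ge0$,
\[
\|F\|\le\|PFP\|+\|P'FP'\|.
\]
The first term has average at most $\av{\tr PFP}_I=\operatorname{rank}P\le2\sum_{\lambda_k>2}(1-\lambda_k^{-1})$.

On the range of $P'$, the matrix $G=P'FP'$ satisfies $G^{-1}\le P'F^{-1}P'$. Since $x+x^{-1}-2\ge0$ for $x>0$,
\[
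\|G\|\le2+\tr(G+G^{-1}-2)\le2+\tr P'(F+F^{-1}-2)P'.
\]
The average of the right side is $2+\sum_{\lambda_k\le2}(\lambda_k-1)\le2+2\sum_{\lambda_k\le2}(1-\lambda_k^{-1})$. Adding the two bounds gives $\av{\|F\|}_I\le2r(I)$. For the other half of \eqref{R2}, exchange $W$ and $W^{-1}$.
\end{proof}

\subsection{Sparse domination with variable norms}
We call a family $\cS$ of cubes from one dyadic lattice \emph{sparse} if $\sum_{J\in\cS,\,J\subset I}|J|\le2\cdot3^n|I|$ for all $I\in\cS$. Define
\[
\varphi_I=|I|^{-1/q}\|XX_I^{-1}\|\1_I,\qquad \psi_I=|I|^{-1/p}\|YY_I^{-1}\|\1_I .
\]

\begin{lm}\label{l:sparse}
Let $f,g$ be bounded with compact support, and put $h=|Yf|$, $h'=|Xg|$. There are $3^n$ sparse families $\cS$ such that
\begin{equation}\label{form}
|(Tf,g)|\le C_T\sum_{\cS}\sum_{I\in\cS}s_1(I)\,(h,\varphi_I)(h',\psi_I),
\end{equation}
with $C_T$ independent of $d$.
\end{lm}

\begin{proof}
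We follow \cite{Le}. The operator $T$ and the grand maximal truncation
\[
\mathcal M_TF(x)=\sup_{J\ni x}\ \operatorname*{ess\,sup}_J|T(F\1_{\R^n\setminus3J})|
\]
are of weak type $(1,1)$ on Hilbert space valued functions, with constants independent of the dimension. Indeed, $\mathcal M_T$ is dominated by the Hardy--Littlewood maximal function plus the maximal truncation of $T$, and the classical theory applies to Hilbert space values.

Given a cube $I$, put $F=X_{3I}^{-1}f\1_{3I}$. For large $C_T$, the set
\[
E=\{x\in I:\ |TF(x)|+\mathcal M_TF(x)>C_T\av{|F|}_{3I}\}
\]
has measure at most $2^{-n-2}|I|$. Let $J$ run over the maximal dyadic subcubes of $I$ with $|E\cap J|>2^{-n-1}|J|$. They cover $E$ up to a null set, their total measure is at most $|I|/2$, and none of them is contained in $E$. Since $T$ commutes with constant matrices, the function
\[
\rho_I=\1_IT(f\1_{3I})-\sum_J\1_JT(f\1_{3J})
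\]
satisfies $|X_{3I}^{-1}\rho_I|\le C_T\av{|X_{3I}^{-1}f|}_{3I}$ a.e.

Start from a cube containing the supports of $f$ and $g$, and iterate. Then $Tf=\sum\rho_I$ a.e.\ on that cube, so
\[
|(Tf,g)|\le C_T\sum_I|3I|\,\av{|X_{3I}^{-1}f|}_{3I}\,\av{|X_{3I}g|}_{3I}.
\]
By the three lattice theorem \cite{LN}, the cubes $3I$ split into $3^n$ sparse families. Finally, for any cube $I$,
\[
|X_I^{-1}f|\le\|XX_I^{-1}\|\,h,\qquad
|X_Ig|=|M_I^*Y_I^{-1}g|\le s_1(I)\|YY_I^{-1}\|\,h'.\qedhere
\]
\end{proof}

All the upper bounds follow from the next statement. Its hypotheses concern only the cubes of $\cS$, which lets us apply it to subfamilies.

\begin{prop}\label{p:main}
Let $1\le t\le s$. Let $\cS$ be a finite sparse family, each cube of which satisfies \eqref{R1}, \eqref{R2} and
\[
s/2\le s_1(I)\le s,\qquad s_2(I)\le t .
\]
Then for all $h,h'\ge0$
\[
\sum_{I\in\cS}(h,\varphi_I)(h',\psi_I)\preceq s^{p-1}t\,\|h\|_p\|h'\|_q .
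\]
\end{prop}

\section{Two measures on a sparse tree}

Fix a family as in Proposition \ref{p:main}. The cubes of $\ch^kI$ cover at most $2\cdot3^n|I|/k$. We may therefore split $\cS$ by generations modulo $k$ and assume that
\begin{equation}\label{thin}
\sum_{J\in\ch I}|J|\le\eta|I|\qquad(I\in\cS).
\end{equation}
The number $\eta\le1/2$ will be chosen in Lemma \ref{l:joint} as a negative power of $D$, so the splitting costs a factor $\preceq1$. Until that choice is made, no implied constant depends on $\eta$.

Define the measures $\mu_I=\varphi_I^q\,dx$ and $\nu_I=\psi_I^p\,dx$. By \eqref{R2} each has mass at most $D$. For $J\subset I$ in $\cS$ put
\[
A_{IJ}=\Bigl(\frac{|J|}{|I|}\Bigr)^{1/q}X_JX_I^{-1},\qquad
B_{IJ}=\Bigl(\frac{|J|}{|I|}\Bigr)^{1/p}Y_JY_I^{-1}.
\]
Then
\begin{equation}\label{cocycle}
|I|^{-1/q}XX_I^{-1}=|J|^{-1/q}XX_J^{-1}A_{IJ}.
\end{equation}
Together with \eqref{R1} this gives
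\begin{equation}\label{dom}
\mu_I\le\|A_{IJ}\|^q\mu_J\ \text{ on }J,\qquad \|A_{IJ}\|^q\le D\mu_I(J).
\end{equation}
The corresponding statements hold for $\nu$, $B$, $Y$ and the exponent $p$, and we refer to them by the same numbers.

\subsection{Each measure alone}

\begin{lm}\label{l:escape}
For $J\subset I$ in $\cS$,
\begin{equation}\label{escape}
\|(M_J^*)^{-1}A_{IJ}\|\preceq\mu_I(E_J)^{1/q},\qquad \|M_J^{-1}B_{IJ}\|\preceq\nu_I(E_J)^{1/p}.
\end{equation}
Moreover, there is $1\le L\preceq s^p$ such that
\begin{gather}
\mu_I(J)\le L\mu_I(E_J),\qquad \nu_I(J)\le L\nu_I(E_J),\label{life}\\
\sum_{J\in\ch^kI}\mu_I(J)\le De^{-k/L},\qquad \sum_{J\in\ch^kI}\nu_I(J)\le De^{-k/L}.\label{decay}
\end{gather}
\end{lm}

\begin{proof}
Since $Y(x)X(x)=\mathbf I$, for a.e.\ $x\in J$ we have
\[
\|(M_J^*)^{-1}A_{IJ}\|=\Bigl(\frac{|J|}{|I|}\Bigr)^{1/q}\|Y_J^{-1}Y(x)\,X(x)X_I^{-1}\|\le|J|\,\psi_J(x)\varphi_I(x).
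\]
Average over $E_J$, whose measure is at least $|J|/2$, and apply H\"older's inequality. The result is the bound $2D^{1/p}\mu_I(E_J)^{1/q}$. The second estimate in \eqref{escape} is symmetric.

By \eqref{dom} and \eqref{escape},
\[
\mu_I(J)\le D\|A_{IJ}\|^q\preceq s^q\mu_I(E_J),
\]
and likewise $\nu_I(J)\preceq s^p\nu_I(E_J)$. This proves \eqref{life}. Each generation thus loses at least the fraction $1/L$ of either measure, which gives \eqref{decay}.
\end{proof}

\subsection{Separation}
The next lemma is the heart of the argument: the joint decay is governed by the second singular value.

\begin{lm}\label{l:joint}
There are $\eta\le1/2$, depending only on $D,p,n$ and with $\eta^{-1}\preceq1$, and a positive integer $K\preceq t^p$, such that \eqref{thin} implies
\begin{equation}\label{joint}
\sum_{J\in\ch^kI}\mu_I(J)^{1/q}\nu_I(J)^{1/p}\le De^{-k/K}\qquad(I\in\cS,\ k\ge0).
\end{equation}
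\end{lm}

\begin{proof}
Put $K=\lceil(t/\eta)^p\rceil$, so that $K\ge2^p>p$. Fix $J\subset I$ in $\cS$, and write $\mu=\mu_I$, $\nu=\nu_I$. It suffices to prove
\begin{equation}\label{step}
\sum_{J'\in\ch J}\mu(J')^{1/q}\nu(J')^{1/p}\le\Bigl(1-\frac1K\Bigr)\mu(J)^{1/q}\nu(J)^{1/p}.
\end{equation}
If $\mu(E_J)\ge p\mu(J)/K$ or $\nu(E_J)\ge p\nu(J)/K$, this follows from H\"older's inequality, because $(1-p/K)^{1/q}\le(1-p/K)^{1/p}\le1-1/K$. So assume that
\begin{equation}\label{slow}
\mu(E_J)<p\mu(J)/K,\qquad \nu(E_J)<p\nu(J)/K .
\end{equation}
Comparing with \eqref{life} we get $K\preceq s^p$, and hence
\begin{equation}\label{gap}
t/s\preceq\eta .
\end{equation}
Write the singular value decomposition as
\[
M_J=s_1(J)\,vu^*+M',
\]
where $|u|=|v|=1$, $M'u=0$, $v^*M'=0$ and $\|M'\|\le t$.

\emph{Step 1: both measures are aligned with the top singular vectors.}
Let $P=\mathbf I-uu^*$. Then $PM_J^*=(M')^*$, so \eqref{escape} and \eqref{slow} give
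\[
\|PA_{IJ}\|\le t\,\|(M_J^*)^{-1}A_{IJ}\|\preceq tK^{-1/q}\mu(J)^{1/q}\le\eta\,\mu(J)^{1/q}.
\]
Insert $\mathbf I=uu^*+P$ in front of $A_{IJ}$ in \eqref{cocycle}. On a cube $J'\in\ch J$ use \eqref{cocycle} once more, for the pair $J,J'$. This gives
\[
\varphi_I\le\varphi_{J'}\,|A_{JJ'}u|\,\|A_{IJ}\|+\varphi_J\,\|PA_{IJ}\|\qquad\text{on }J'.
\]
Taking norms in $L^q(J')$ and using \eqref{dom}, we obtain
\begin{equation}\label{al1}
\mu(J')^{1/q}\preceq\mu(J)^{1/q}\bigl(|A_{JJ'}u|+\eta\,\mu_J(J')^{1/q}\bigr).
\end{equation}
Since $(\mathbf I-vv^*)M_J=M'$, the same argument gives
\begin{equation}\label{al2}
\nu(J')^{1/p}\preceq\nu(J)^{1/p}\bigl(|B_{JJ'}v|+\eta\,\nu_J(J')^{1/p}\bigr).
\end{equation}

\emph{Step 2: aligned measures separate.}
Directly from the definitions,
\[
B_{JJ'}M_JA_{JJ'}^*=\frac{|J'|}{|J|}\,M_{J'} .
\]
The term $s_1(J)vu^*$ contributes to the left side a rank one matrix of norm $s_1(J)|A_{JJ'}u||B_{JJ'}v|$. Since $s_1(J)\ge s/2$ and $\|M_{J'}\|\le s$, it follows that
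\[
|A_{JJ'}u|\,|B_{JJ'}v|\le2\frac{|J'|}{|J|}+\frac{2t}{s}\|A_{JJ'}\|\,\|B_{JJ'}\|.
\]
By \eqref{dom}, $\|A_{JJ'}\|\preceq\mu_J(J')^{1/q}$ and $\|B_{JJ'}\|\preceq\nu_J(J')^{1/p}$. Also $\sum_{J'}\mu_J(J')^{1/q}\nu_J(J')^{1/p}\le D$. Hence \eqref{thin} and \eqref{gap} give
\[
\sum_{J'\in\ch J}|A_{JJ'}u|\,|B_{JJ'}v|\preceq\eta .
\]

Now multiply \eqref{al1} by \eqref{al2} and sum over $J'$. The three terms containing $\eta$ are handled by the same bounds. The left side of \eqref{step} is therefore at most $D^C\eta\,\mu(J)^{1/q}\nu(J)^{1/p}$, with $C$ independent of $\eta$. The choice $\eta=D^{-C-1}$ makes the factor at most $1/2\le1-1/K$.
\end{proof}

Since $t\le s$, we may enlarge $L$ and assume from now on that $K\le L\preceq s^p$.

\section{Upper bounds}

\subsection{An embedding lemma}

\begin{lm}\label{l:emb}
Let $\cS'\subset\cS$ and $c>0$. Suppose that $\sum_{J\in\cS',\,J\subset I}\mu_I(J)\le c$ for all $I\in\cS'$. Then
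\[
\sum_{I\in\cS'}(h,\varphi_I)^p\preceq c\,\|h\|_p^p .
\]
The same holds with $\nu,\psi,q$ in place of $\mu,\varphi,p$.
\end{lm}

\begin{proof}
Put $N_I=\sum_{J\in\cS',\,J\subset I}\1_J$. For an integer $k\ge1$ we have the pointwise bound
\[
N_I^k\le k\sum_{J\in\cS',\,J\subset I}\1_JN_J^{k-1}.
\]
By \eqref{dom}, $\mu_I\le D\mu_I(J)\mu_J$ on $J$. Induction on $k$ now gives $\int N_I^k\,d\mu_I\le D\,k!\,(Dc)^k$.

Let $\omega_I=(1+N_I/c)^2$. Then $\int\omega_I^{q/p}d\mu_I\preceq1$, and H\"older's inequality gives
\[
(h,\varphi_I)^p\le\int_I\frac{h^p}{\omega_I}\,dx\ \Bigl(\int\omega_I^{q/p}d\mu_I\Bigr)^{p/q}\preceq\int_I\frac{h^p}{\omega_I}\,dx .
\]
For fixed $x$, the numbers $N_I(x)$ with $x\in I\in\cS'$ are distinct positive integers. Hence $\sum_{I\ni x}\omega_I(x)^{-1}\le\sum_{N\ge1}(1+N/c)^{-2}\le c$. The proof for $\nu$ is identical.
\end{proof}

\subsection{Colouring the cubes: proof of Proposition \ref{p:main}}
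For $m\ge0$ let $k_m=2^mK$. A cube $J\in\cS$ is \emph{$m$-blue} if it belongs to $\ch^{k_m}I'$ for some $I'\in\cS$ and $\mu_{I'}(J)<\nu_{I'}(J)$. Otherwise it is \emph{$m$-red}.

The smaller of two numbers is at most their weighted geometric mean. So by \eqref{joint}, the $m$-red cubes of $\ch^{k_m}I'$ have total $\nu_{I'}$ measure at most $De^{-2^m}$. The same bound holds for the $\mu_{I'}$ measure of the $m$-blue ones. Sum over $I'\in\ch^{k-k_m}I$, using \eqref{dom} and \eqref{decay}. For $k\ge k_m$ this gives
\begin{equation}\label{colour}
\sum_{\substack{J\in\ch^kI\\ J\ m\text{-red}}}\nu_I(J)+\sum_{\substack{J\in\ch^kI\\ J\ m\text{-blue}}}\mu_I(J)\preceq e^{-2^m}e^{-(k-k_m)/L}.
\end{equation}

Let $m_*\ge0$ be the least integer with $2^{m_*}\ge\log(L/K)$. Classify the cubes by their colour at level $m_*$ and by the least $m\ge0$ such that the colour is the same at all levels $m,\dots,m_*$. Let $\cS'$ be the red class with index $m$, and fix $I\in\cS$.

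To estimate the $\nu_I$ measures we use \eqref{decay} for the generations $k<k_m$. For $k_j\le k<k_{j+1}$ with $m\le j<m_*$ we use \eqref{colour} at level $j$, and for $k\ge k_{m_*}$ we use it at level $m_*$. Thus
\[
\sum_{J\in\cS',\,J\subset I}\nu_I(J)\preceq k_m+\sum_{j\ge m}k_je^{-2^j}+Le^{-2^{m_*}}\preceq2^mK .
\]
If $m\ge1$, the cubes of $\cS'$ are $(m-1)$-blue, so \eqref{decay} and \eqref{colour} give
\[
\sum_{J\in\cS',\,J\subset I}\mu_I(J)\preceq2^mK+Le^{-2^{m-1}} .
\]
For $m=0$ this last bound follows from \eqref{decay} alone. For a blue class the two estimates hold with $\mu$ and $\nu$ exchanged.

Apply H\"older's inequality and Lemma \ref{l:emb}. As $1/q\ge1/p$, for a class of either colour we get
\[
\sum_{I\in\cS'}(h,\varphi_I)(h',\psi_I)\preceq\bigl(2^mK+Le^{-2^{m-1}}\bigr)^{1/q}(2^mK)^{1/p}\,\|h\|_p\|h'\|_q .
\]
Since $2^{m_*}\le1+2\log(L/K)$, the sum of these constants over $m\le m_*$ is
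\[
\preceq2^{m_*}K+L^{1/q}K^{1/p}\preceq L^{1/q}K^{1/p}\preceq s^{p-1}t. \qquad\qed
\]

\subsection{Proof of Theorems \ref{t:det}, \ref{t:two} and \ref{t:p} for matrix weights}
Bounded compactly supported functions are dense in $L^p(W)$ and in its dual. It is therefore enough to bound the finite partial sums in \eqref{form} by a suitable multiple of $\|h\|_p\|h'\|_q$. We normalize this product to be $1$.

\emph{Theorem \ref{t:det}.} Split each sparse family into the classes
\[
2^i\le s_1(I)<2^{i+1},\qquad 2^j\le s_2(I)<2^{j+1},\qquad l\le r(I)<l+1 .
\]
By Lemma \ref{l:rank} and Proposition \ref{p:main}, one class contributes at most $C(2l+2)^C4^i2^j$ to \eqref{form}. Since $\log\lambda\ge1-\lambda^{-1}$,
\[
[W]_{\det}\ge\prod_k\lambda_k(I)\ge\lambda_1(I)\lambda_2(I)\,e^{r(I)-3}.
\]
So the class is empty unless $4^i\le e^{3-l}4^{-j}[W]_{\det}$. Summing first over $i$, we bound the total by
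\[
C[W]_{\det}\sum_{j\ge0}\sum_{l\ge1}2^{-j}(2l+2)^Ce^{-l}\le C'[W]_{\det}.
\]

\emph{Theorem \ref{t:two}.} Split according to $i$ only. Apply Proposition \ref{p:main} with $D=2r$, $s=2^{i+1}$ and $t=\min\{s,Q_2^{1/2}\}$, and sum over $4^i\le Q_1$.

\emph{Theorem \ref{t:p}.} Let $p\ge2$, take $D=2d^p$, and split according to $i$ and $j$. One class contributes at most $C_{p,d}\,2^{ip+j}$. All singular values are at least $1$, so a nonempty class satisfies $2^{(i+j)p}\le[W]_{p,\det}$. The total is at most $C_{p,d}[W]_{p,\det}\sum_j2^{-j(p-1)}$.

For $p<2$, apply this to $T^*$ on the dual space $L^q(W^{-q/p})$. Passing to the dual weight exchanges $X_I$ and $Y_I$, so its characteristic is $[W]_{p,\det}^{q/p}$, and $q/p=1/(p-1)$.\qed

\subsection{Operator weights}\label{s:op}
An operator weight is a weakly measurable function $W$ whose values are bounded, positive, boundedly invertible operators on a separable Hilbert space, and for which $\av W_I$ and $\av{W^{-1}}_I$ exist weakly as bounded operators. Define $\lambda_k(I)$ as the $k$th max-min value of the quotient
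\[
(\av W_Ie,e)\big/(\av{W^{-1}}_I^{-1}e,e),
\]
and put $[W]_{\det}=\sup_I\prod_k\lambda_k(I)$. When it is finite, the product is a Fredholm determinant.

Let $W_F$ be the compression of $W$ to a finite dimensional subspace $F$. For an $F$-valued function $f$ with $\av f_I=e$, the Cauchy--Schwarz inequality gives $(\av{W^{-1}}_I^{-1}e,e)\le\av{(Wf,f)}_I$. Taking $f=W_F^{-1}\av{W_F^{-1}}_I^{-1}e$, we get
\[
(\av{W^{-1}}_I^{-1}e,e)\le(\av{W_F^{-1}}_I^{-1}e,e)\qquad(e\in F).
\]
The numerator of the quotient is unchanged on $F$, so compression does not increase any $\lambda_k(I)$. Thus $[W_F]_{\det}\le[W]_{\det}$.

The operator $T$ preserves $F$-valued functions, and the bounded compactly supported functions with finite dimensional range are dense in $L^2(W)$. Since the matrix bound does not depend on $\dim F$, this completes the proof of Theorem \ref{t:det}.\qed

\section{Lower bound for the Hilbert transform}

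If $\prod Q_k<\infty$, the uniform bound in Theorem \ref{t:iff} follows from Theorem \ref{t:det}. Assume now that $\prod Q_k=\infty$, and put
\[
\varepsilon_j^2=\min\{1,Q_{3j}-1\},\qquad \sigma_j=\varepsilon_1^2+\dots+\varepsilon_j^2 .
\]
The sequence $\varepsilon_j$ is positive and nonincreasing, and $\sigma_j\to\infty$. In particular $\sum\varepsilon_j=\infty$. In this section $C$ denotes absolute constants.

\subsection{A triangular matrix}
Fix an integer $m_0\ge1$ and define, for $x\ge0$,
\[
G(x)=\sum_{m=1}^{m_0}\varepsilon_m2^{-m}e^{-2^{-m}x}.
\]
Let $\Gamma$ be the $N\times N$ matrix with entries $\gamma_{jk}=\varepsilon_j\varepsilon_kG(\sigma_k-\sigma_j)$ for $j<k$, and $\gamma_{jk}=0$ otherwise. Let $u=(\varepsilon_1,\dots,\varepsilon_N)$.

\begin{lm}\label{l:Gamma}
The matrix $\Gamma$ has the following properties.
\begin{enumerate}
\item[(i)] Its $j$th row and its $j$th column have norm at most $C\varepsilon_j$.
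\item[(ii)] For every $j_0$, the $l$th singular value of the corner $(\gamma_{jk})_{j<j_0\le k}$ is at most $C\varepsilon_l$.
\item[(iii)] If $N$ is large enough, then $(\Gamma u,u)\ge\frac14|u|^2\sum_{m\le m_0}\varepsilon_m$.
\end{enumerate}
\end{lm}

\begin{proof}
The terms of $G$ with $m\ge l$ add up to at most $C\varepsilon_l/(1+x)$. Also, the sum of $\varepsilon_j^2$ over those $j$ for which $\sigma_j$ lies in a given unit interval is at most $2$. These two facts, with $l=1$, give (i).

Each term of $G$ contributes a matrix of rank at most one to the corner. So the terms with $m<l$ contribute rank at most $l-1$. The remaining matrix has entries at most $C\varepsilon_l\varepsilon_j\varepsilon_k/(1+\sigma_k-\sigma_j)$. Group the indices according to $a=\lfloor\sigma_{j_0}-\sigma_j\rfloor$ and $b=\lfloor\sigma_k-\sigma_{j_0}\rfloor$. Hilbert's inequality for the matrix $(1+a+b)^{-1}$ then bounds its norm by $C\varepsilon_l$. This proves (ii).

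The function $G$ decreases, and the steps $\sigma_k-\sigma_{k-1}$ are at most $1$. Hence, if $\sigma_j\le\sigma_N/2$,
\[
\sum_{j<k\le N}\varepsilon_k^2G(\sigma_k-\sigma_j)\ge\int_1^{\sigma_N/2}G(x)\,dx .
\]
As $N\to\infty$ the integral tends to $\sum_{m\le m_0}\varepsilon_me^{-2^{-m}}\ge0.6\sum_{m\le m_0}\varepsilon_m$. The sum of $\varepsilon_j^2$ over these $j$ is at least $\sigma_N/2-1$, while $|u|^2=\sigma_N$. This gives (iii).
\end{proof}

\subsection{Construction of the weight}
Fix $N$ as in (iii). For a large $R\ge2$ and a small $\tau>0$, define on $\R$
\[
Z(x)=\diag\bigl(e^{iR^jx}\bigr)_{j=1}^N,\qquad \Phi=Z\Gamma Z,\qquad
U=\begin{pmatrix}\mathbf I&\tau\Phi\\0&\mathbf I\end{pmatrix},\qquad W=U^*U .
\]
The constant $\tau$ will be absolute, while $R$ will depend on $N$ and on the sequence $\varepsilon_j$.

\subsection{Tracking the eigenvalues}
Fix an interval $I$ and let $\Phi_0=\Phi-\av\Phi_I$. The numbers $\lambda_k(I)$ do not change when $W$ is replaced by $S^*WS$ with a constant invertible $S$. So we may replace $\Phi$ by $\Phi_0$ in $U$, after which
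\[
\av W_I=\mathbf I\oplus\bigl(\mathbf I+\tau^2\av{\Phi_0^*\Phi_0}_I\bigr),\qquad
\av{W^{-1}}_I=\bigl(\mathbf I+\tau^2\av{\Phi_0\Phi_0^*}_I\bigr)\oplus\mathbf I .
\]
Thus the numbers $\lambda_k(I)-1$ are the eigenvalues of
\begin{equation}\label{var}
\tau^2\bigl(\av{\Phi_0\Phi_0^*}_I\oplus\av{\Phi_0^*\Phi_0}_I\bigr).
\end{equation}
Both blocks can only increase if $\av\Phi_I$ is replaced by another constant matrix in the definition of $\Phi_0$.

Let $j_0$ be the first index with $R^{j_0}|I|>R^{-1/2}$, or $j_0=N+1$ if there is none up to $N$. For $j<j_0$, the function $e^{iR^jx}$ is constant on $I$ up to an error $R^{-1/2}$. For $j_0\le j<k$,
\[
\bigl|\av{e^{i(R^k-R^j)x}}_I\bigr|\le4R^{-1/2}.
\]
Split $\Gamma=\Gamma^0+\Gamma'+\Gamma''$ into the blocks $j<k<j_0$, $j<j_0\le k$ and $j_0\le j<k$. Let $Z_0$ be the value of $Z$ at a point of $I$. The following hold up to errors of norm at most $C_NR^{-1/2}$, uniformly in $I$.
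\begin{itemize}
\item The function $Z\Gamma^0Z$ is constant on $I$.
\item The average $\av{Z\Gamma'\Gamma'^*Z^*}_I$ equals $Z_0\Gamma'\Gamma'^*Z_0^*$.
\item The averages of $Z^*\Gamma'^*\Gamma'Z$, $Z\Gamma''\Gamma''^*Z^*$ and $Z^*\Gamma''^*\Gamma''Z$ are diagonal, because they involve only indices $\ge j_0$.
\end{itemize}
By Lemma \ref{l:Gamma}(i), these diagonal matrices are at most $C\Delta$, where $\Delta=\diag(\varepsilon_j^2)$. Choose $R$ so large that all the errors are at most $\varepsilon_N^2$. They are then absorbed by $\Delta$, and we obtain
\[
\av{\Phi_0\Phi_0^*}_I\le C\bigl(Z_0\Gamma'\Gamma'^*Z_0^*+\Delta\bigr),\qquad \av{\Phi_0^*\Phi_0}_I\le C\Delta .
\]

There are three matrices on the right. By Lemma \ref{l:Gamma}(ii), the $l$th eigenvalue of each is at most $C\varepsilon_l^2$. By the min-max principle, the eigenvalue of \eqref{var} with index $3l-2$ is at most $C\tau^2\varepsilon_l^2$. Fix $\tau$ so that $C\tau^2\le1$. Then for $3l-2\le k\le3l$,
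\[
\lambda_k(I)\le1+\varepsilon_l^2\le Q_{3l}\le Q_k .
\]
So $W$ belongs to the class in Theorem \ref{t:iff}.

\subsection{Final estimate}
The norm of $\cH$ on $L^2(W)$ equals the unweighted norm of $U\cH U^{-1}$. The upper right block of this operator is $\tau(\Phi\cH-\cH\Phi)$.

Take a scalar function $\chi$ with $\|\chi\|_2=1$ and frequencies in $(-1,1)$, and put $f=\chi Z^*u$ and $g=\chi Zu$. Then $f$ has only negative frequencies and $g$ only positive ones, so $\cH f=if$ and $\cH^*g=ig$. Therefore
\[
\bigl((\Phi\cH-\cH\Phi)f,g\bigr)=2i(\Phi f,g)=2i(\Gamma u,u).
\]
Since $\|f\|_2=\|g\|_2=|u|$, Lemma \ref{l:Gamma}(iii) gives
\[
\|\cH\|_{L^2(W)\to L^2(W)}\ge\frac\tau2\sum_{m\le m_0}\varepsilon_m .
\]
The right side tends to infinity with $m_0$. This proves Theorem \ref{t:iff}.\qed

\end{document}
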